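\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[boxed]{algorithm2e}
\usepackage{enumitem}
\setlist{nosep}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Dom}{\mathrm{Dom}}

\title{Optimal Online Algorithms for Weighted Flow Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to constant factors, the competitive ratio of minimizing weighted flow time on a single machine with preemption. Let $P$, $D$ and $W$ be the ratios between the largest and the smallest processing time, density and weight, and let $M=\min(W,\log P,\log D)$. The best previous guarantee is $O(\log\min(P,D,W))$, due to Azar and Touitou (FOCS 2018). We give a deterministic $O(\log M)$-competitive algorithm and a randomized $O(\log\log M)$-competitive algorithm. In terms of $P$ alone, these ratios are $O(\log\log P)$ and $O(\log\log\log P)$. Neither algorithm needs to know the parameters. Both are optimal: we prove an $\Omega(\log M)$ lower bound for deterministic algorithms, and the randomized guarantee matches a recent lower bound of Lindermayr (2026).
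\end{abstract}

\section{Introduction}

Jobs with processing times and weights arrive online at a single machine, which may preempt them freely. The flow time of a job is the time from its release to its completion, and the objective is the weighted sum of the flow times.

Guarantees for this problem are stated in terms of three parameters: the ratio $P$ of the largest to the smallest processing time, the same ratio $W$ for weights, and the same ratio $D$ for densities. Bansal and Dhamdhere \cite{BD} gave an $O(\log W)$-competitive algorithm, and Azar and Touitou \cite{AT} obtained $O(\log\min(P,D,W))$. No better ratio was known, even with randomization. Bansal and Chan \cite{BC} proved a deterministic lower bound of
\[
\Omega\Bigl(\min\Bigl(\sqrt{\log W/\log\log W},\ \sqrt{\log\log P/\log\log\log P}\Bigr)\Bigr),
\]
and Lindermayr \cite{Lin} recently proved the first superconstant bound for randomized algorithms. The remaining gaps were at least quadratic, and in most cases at least exponential.

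\subsection*{Our Results}

We close these gaps. Take each of $P,D,W$ to be at least $16$, and write
\[
M=\min(W,\log P,\log D).
\]
We prove the following.
\begin{itemize}
\item There is a deterministic $O(\log M)$-competitive algorithm (Theorem \ref{thm:det}).
\item There is a randomized algorithm that is $O(\log\log M)$-competitive against an oblivious adversary (Theorem \ref{thm:rand}).
\item Every deterministic algorithm has competitive ratio $\Omega(\log M)$ on instances whose three ratios are at most $P,D,W$ (Theorem \ref{thm:lower}). In particular, the $O(\log W)$ bound of \cite{BD} is optimal for deterministic algorithms.
\end{itemize}
\smallskip
The algorithms are not told $P$, $D$ or $W$. By \cite[Theorem 1.2]{Lin}, every randomized algorithm has ratio $\Omega(\min(\log\log W,\log\log\log\min(P,D)))=\Omega(\log\log M)$ on such instances, when the number of jobs is unrestricted. The optimal ratio is therefore $\Theta(\log M)$ without randomization and $\Theta(\log\log M)$ with it. For one parameter at a time this reads as follows.

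\begin{center}
\begin{tabular}{l|ccc}
 & $W$ & $P$ & $D$\\\hline
previous upper bound & $O(\log W)$ & $O(\log P)$ & $O(\log D)$\\
deterministic ratio & $\Theta(\log W)$ & $\Theta(\log\log P)$ & $\Theta(\log\log D)$\\
randomized ratio & $\Theta(\log\log W)$ & $\Theta(\log\log\log P)$ & $\Theta(\log\log\log D)$
\end{tabular}
\end{center}

\subsection*{Related Work}

With equal weights, running the job of shortest remaining processing time is optimal \cite{Sch}. The first nontrivial guarantee for general weights is the $O(\log^2P)$ bound of Chekuri, Khanna and Zhu \cite{CKZ}, whose algorithm must know $P$. Bansal and Dhamdhere \cite{BD} keep one bin for each weight class and balance the bins. Azar and Touitou \cite{AT} extend this approach to bins of processing times and of densities. Each of these bin algorithms pays $O(1)$ times the optimum for every bin.

The lower bound of \cite{BC} amplifies a gap step by step, using an adaptive adversary. Lindermayr \cite{Lin} makes the amplification oblivious by measuring the gap at a random checkpoint. His bound also involves the number of jobs, a parameter that we do not study.

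A constant competitive ratio is possible with speed augmentation \cite{BLMP}. Offline, an $O(\log\log P)$-approximation \cite{BP} was followed by a pseudo-polynomial constant approximation \cite{BGK} and eventually by a polynomial-time approximation scheme \cite{ARW}.

\subsection*{Our Technique}

\textbf{The fluid schedule.} Both algorithms simulate one auxiliary schedule. It has no bins. All jobs share a vertical axis, on which each job takes up a length proportional to its weight times its unprocessed fraction, and the topmost job is processed. A job receives a \emph{floor} on arrival and never goes below it. We choose the floors so that the height of the layout is at most $7$ times the living weight of the optimum. To prove this we use the volume covered by a bar, following \cite{BD,AT}. The continuous form of covering and the rounding of densities come from the density bins of \cite{AT}.

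The height pays for every job that is less than half processed. It does not pay for nearly finished jobs, which take up almost no length but carry their full weight.

\textbf{Deterministic algorithm.} The floors have a second property. When a job $G$ is first processed, the partially processed jobs just below it that are no heavier than $G$ have little volume. We can therefore finish those jobs during the first half of the time meant for $G$, and keep $G$ alive in their place. If this is done within each weight class, the surviving jobs of a class are well spaced along the axis. A class also has only $O(\log\min(P,D))$ survivors, so only the $O(\log M)$ heaviest classes matter.

\textbf{Randomized algorithm.} Now $G$ also replaces lighter jobs, down to a random point below it. Keeping $G$ alive then clears a stretch of the axis of almost all lighter jobs, and we charge the weight of $G$ to that stretch. The random point has a truncated exponential distribution, as in ski rental \cite{KMMO} and in probabilistic partitions of metrics \cite{Bar}. This makes it unlikely that the stretch is later cut to a very short but nonempty piece. As a result, $\kappa$ weight classes together cost only $O(\log\kappa)$ times the height.

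\textbf{Lower bound.} We use the ingredients of \cite{BC}: decreasing scales, a heavy job, an adaptively chosen stopping time, and a final stream of short jobs. Our adversary always stops when the heavy job is almost finished, and it schedules the weight classes like the digits of a counter. Each doubling of $W$ then adds a constant to the ratio.

\section{Preliminaries}

\subsection{The Model}

An instance is a finite set of jobs. Job $J$ has a release time $r(J)\ge0$, a processing time (or volume) $p(J)>0$ and a weight $w(J)>0$, all revealed at time $r(J)$. As in \cite{AT}, its density is $d(J)=p(J)/w(J)$. A schedule that completes each job $J$ at time $c(J)$ costs $\sum_Jw(J)(c(J)-r(J))$. A randomized algorithm is judged by its expected cost on an instance that is fixed in advance.

Simultaneous releases are handled one after another, before a job is chosen for processing. We write $t^-$ for the state just before a given release at time $t$. Logarithms are to base $2$, and $|X|$ denotes the length of a set $X$ of reals.

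\subsection{Common Definitions}

A job is \emph{alive} in a schedule from its release until its completion. Let $W(t)$ and $W^*(t)$ be the weight alive at time $t$ in the algorithm and in an optimal schedule. We may assume that the optimal schedule is non-idling. All non-idling schedules have the same total remaining volume, which we call $V(t)$. The cost of the algorithm is $\int W(t)\,dt$, which gives the standard local criterion.

\begin{obs}\label{obs:local}
If $\E[W(t)]\le c\cdot W^*(t)$ at all times, the algorithm is $c$-competitive.
\end{obs}

For the upper bounds we round every weight up to a power of $2$, at the cost of a factor of $2$ in the ratio. The symbols $P,D,W,M$ continue to refer to the original instance.

\begin{defn}
For the rounded instance:
\begin{itemize}
\item $\rho(J)$ is the largest power of $2$ that is at most $d(J)$. Thus $w(J)\le p(J)/\rho(J)<2w(J)$.
\item $K=1+\log(w_{\max}/w_{\min})$ is the number of powers of $2$ spanned by the weights.
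\item $L$ is the largest number of distinct values of $\rho$ among jobs of one weight.
\end{itemize}
\end{defn}

We have $K\le\log W+2$ and $L\le\log\min(P,D)+3$, and hence
\begin{equation}\label{eq:KL}
\min(K,\log L)\le\log M+2.
\end{equation}

\begin{obs}\label{obs:sum}
For $x>0$ and $N\ge1$, the sum of $\min(N\lambda,x)$ over all powers of two $\lambda\le x$ is at most $(\log N+3)x$.
\end{obs}

Indeed, each of the $\lceil\log N\rceil$ largest terms is at most $x$, and the rest sum to at most $2x$.

\section{The Fluid Schedule}

The fluid schedule $\F$ is a deterministic, non-idling online schedule that our algorithms simulate. Let $q_t(J)$ be the remaining volume of $J$ in $\F$. A job is \emph{pending} if it is alive in $\F$.

\begin{defn}
Let $G$ and $J$ be distinct jobs.
\begin{itemize}
\item $G$ \emph{precedes} $J$ if $\rho(G)>\rho(J)$, or if $\rho(G)=\rho(J)$ and $G$ was released after $J$.
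\item $G$ \emph{dominates} $J$ if $G$ precedes $J$ and $w(G)\le w(J)$.
\end{itemize}
\end{defn}

Precedence is a total order, and domination is transitive. On release, each job $J$ gets a permanent \emph{floor} $a(J)>0$, which we specify below.

\begin{defn}
The \emph{layout} at time $t$ places the pending jobs on $[0,\infty)$ in order of precedence. Job $J$ \emph{occupies} the lowest $q_t(J)/\rho(J)$ units of length in $[a(J),\infty)$ that are still free. These form a finite union of intervals $[x,y)$. The \emph{height} $H(t)$ is the supremum of the occupied points, or $0$ if there are none. The \emph{top job} is the one that occupies the points just below $H(t)$.
\end{defn}

\begin{defn}
A job $J$ is \emph{started} at the time $\tau(J)$ at which $\F$ begins to process it. Its \emph{base} $\sigma(J)$ is the lowest point that it occupies at that time. A job is \emph{active} if it is started and pending.

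Let $\Dom_t(J)$ be the set of active jobs that dominate $J$. For $G\in\Dom_t(J)$, let $Q_t(J,G)$ be the sum of $q_t(G')$ over all $G'\in\Dom_t(J)$ with $\sigma(G')\ge\sigma(G)$. Define
\begin{equation}\label{eq:floor}
a_t(J)=\max\left(\frac{w(J)}4,\ \max_{G\in\Dom_t(J)}\left[\sigma(G)+\min\left(\frac{w(J)}4,\frac{Q_t(J,G)}{\rho(J)}\right)\right]\right),
\end{equation}
where the inner maximum is omitted if $\Dom_t(J)$ is empty.
\end{defn}

\begin{algorithm}[H]
\caption{The fluid schedule $\F$}
When a job $J$ is released at time $t$, set $a(J)=a_t(J)$.\\
Whenever some job is pending, process the top job of the layout.
\end{algorithm}

\section{Analysis of the Fluid Schedule}

The goal of this section is the following bound.

\begin{thm}\label{thm:height}
At all times, $H(t)\le7\,W^*(t)$.
\end{thm}

Give each occupied point the value $\rho$ of its occupant, and give free points the value $0$. The \emph{volume under the bar $x$}, written $B(x,t)$, is the integral of these values over $[0,x)$. In particular, $B(H(t),t)=V(t)$. We begin with facts that hold for any choice of floors.

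\begin{prop}\label{prop:layout}\leavevmode
\begin{enumerate}[label=(\alph*)]
\item If $J$ occupies $y$, then all of $[a(J),y]$ is occupied by $J$ and jobs that precede it. If a pending job $G$ precedes $J$ and $a(G)\le a(J)$, then $G$ lies entirely below $J$.
\item Between releases, the layout changes only by being cut off at the current height.
\item When $J$ is released, every occupied point keeps its occupant or passes to a job that precedes that occupant. Moreover, with $\ell=p(J)/\rho(J)$, every $x\ge a(J)$ satisfies
\[
B(x+\ell,t)\ge B(x,t^-)+p(J).
\]
\item An active job occupies no point below its base.
\end{enumerate}
\end{prop}

\begin{proof}
Part (a) holds because each job takes the lowest free points above its floor. For (b), processing frees the highest occupied points, and no other job would choose these over the points it already has.

For (c), let $U$ be an initial segment of the precedence order, and let $O_U$ be the set that its jobs occupy. If we read the axis as time, $O_U$ is the set of busy times of a non-idling machine that receives work $q_t(G)/\rho(G)$ at time $a(G)$, for each $G\in U$. So $O_U$ does not depend on the order in which the jobs of $U$ are placed.

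If $J\notin U$, the release does not change $O_U$. If $J\in U$, we may place $J$ last, so $O_U$ gains the lowest $\ell$ units outside it above $a(J)$. Thus $O_U$ never shrinks, which is the first claim. Now let $J\in U$ and $x\ge a(J)$. Either all the new points lie below $x+\ell$, or $O_U$ now contains $[x,x+\ell)$. In both cases the new length of $O_U$ below $x+\ell$ exceeds its old length below $x$ by at least $\ell$. Apply this to the sets $U_\theta=\{G:\rho(G)>\theta\}$. The second claim follows, since $B(x,t)=\int_0^\infty|O_{U_\theta}\cap[0,x)|\,d\theta$ and $J\in U_\theta$ for all $\theta<\rho(J)$.

For (d), the lowest point of $J$ is the first point of $[a(J),\infty)$ that no preceding job occupies. By (b) and (c), it never moves down.
\end{proof}

The next two lemmas use the definition of the floors.

\begin{lem}\label{lem:order}
While $J$ is pending, $a_t(J)=a(J)$, and every pending job that dominates $J$ lies entirely below $J$. In particular, $\F$ does not process such a job.
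\end{lem}

\begin{proof}
We show by induction over the releases that $a(G)\le a(J)$ whenever $G$ dominates $J$ and both are pending. As long as this holds, Proposition \ref{prop:layout}(a) puts $G$ below $J$. Hence no job that dominates a pending job $J$ is processed, and $a_t(J)$ keeps its initial value.

Consider the time $t$ at which the later of $G$ and $J$ is released. By the above, $a(G)=a_t(G)$ and $a(J)=a_t(J)$. We have $\Dom_t(G)\subseteq\Dom_t(J)$, $w(G)\le w(J)$ and $\rho(G)\ge\rho(J)$. Comparing \eqref{eq:floor} term by term gives $a_t(G)\le a_t(J)$.
\end{proof}

\begin{lem}\label{lem:dense}
Let $J$ be active at time $t$, and write $w=w(J)$, $\rho=\rho(J)$ and $\sigma=\sigma(J)$. For all $0\le x\le y\le\sigma$,
\begin{align}
B(\sigma,t)-B(x,t)&\ge\tfrac\rho2\left(\sigma-x-\tfrac w4\right),\label{eq:dense1}\\
B(y,t)-B(x,t)&\ge\tfrac\rho2\left(y-x-\tfrac w2\right).\label{eq:dense2}
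\end{align}
\end{lem}

\begin{proof}
The height stays above $\sigma$ while $J$ is active. By Proposition \ref{prop:layout}, the values of the points below $\sigma$ do not decrease during that time. So it suffices to consider $t=\tau(J)$, and we drop $t$ from the notation. We use induction on the start time.

By \eqref{eq:floor} and Lemma \ref{lem:order}, we can write $a(J)=s+\delta$ with $0<\delta\le w/4$. Here either $s=0$, or $s=\sigma(G)$ for some $G\in\Dom(J)$ with $Q(J,G)\ge\rho\delta$. All points of $[s+\delta,\sigma)$ have value at least $\rho$. Since $B$ is nondecreasing, this gives
\begin{equation}\label{eq:upper}
B(y)-B(x)\ge\tfrac\rho2\left(y-x-\tfrac w4\right)\qquad\text{for }s\le x\le y\le\sigma.
\end{equation}
This settles the case $x\ge s$.

Suppose that $x<s$, so that $G$ exists. Both inequalities hold for $G$ by induction. They remain true when $\rho(G)$ and $w(G)$ are replaced by $\rho$ and $w$, because $G$ dominates $J$ and the left sides are nonnegative. This proves \eqref{eq:dense2} for $y\le s$, and it also gives
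\begin{equation}\label{eq:lower}
B(s)-B(x)\ge\tfrac\rho2\left(s-x-\tfrac w4\right).
\end{equation}
For $y>s$, we obtain \eqref{eq:dense2} by adding \eqref{eq:lower} to \eqref{eq:upper} for the interval $[s,y]$.

Finally, the jobs counted in $Q(J,G)$ lie in $[s,\sigma)$, by Proposition \ref{prop:layout}(d) and Lemma \ref{lem:order}. Therefore
\[
B(\sigma)-B(s)\ge\max\bigl(\rho\delta,\ \rho(\sigma-s-\delta)\bigr)\ge\tfrac\rho2(\sigma-s).
\]
Adding \eqref{eq:lower} yields \eqref{eq:dense1}.
\end{proof}

We now obtain the two arrival properties on which the bar argument of \cite{BD,AT} rests.

\begin{lem}\label{lem:arrival}
If $J$ is released at time $t$, then for every $x\ge0$,
\[
B(x,t)\ge B(x,t^-)\qquad\text{and}\qquad B(x+7w(J),t)\ge B(x,t^-)+p(J).
\]
\end{lem}

\begin{proof}
The first inequality follows from Proposition \ref{prop:layout}(c). Write $w=w(J)$. If $x+5w\ge a(J)$, the second follows from the same proposition applied at $x+5w$, since $p(J)/\rho(J)<2w$.

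Otherwise, \eqref{eq:floor} provides an active job $G$ that dominates $J$ and has $\sigma(G)\ge a(J)-w/4>x+\frac92w$. Inequality \eqref{eq:dense2} for $G$ gives
\[
B(x+\tfrac92w,t^-)-B(x,t^-)\ge2\rho(J)w>p(J),
\]
and the first inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:height}]
Fix $t$, and let $S$ be the set of jobs alive in the optimum at time $t$. For $t'\le t$, consider the jobs of $S$ released by $t'$. Let $x(t')$ be $7$ times their weight, and let $v(t')$ be their remaining volume in the optimum at time $t'$. We claim that $B(x(t'),t')\ge v(t')$ throughout.

This holds initially, and Lemma \ref{lem:arrival} preserves it at every release. If there is no release between $t'$ and $t''>t'$, then $B(x,t'')=\min(B(x,t'),V(t''))$ by Proposition \ref{prop:layout}(b). Also $v(t'')\le\min(v(t'),V(t''))$, so the claim is preserved again. At time $t$ it says that $B(7W^*(t),t)\ge V(t)$. Hence nothing lies above $7W^*(t)$.
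\end{proof}

The algorithms need one more property of $\F$. Let $u(t_1,t_2)$ be the infimum of $H$ over $[t_1,t_2]$.

\begin{lem}\label{lem:same}
Suppose that $J_1$ and $J_2$ have equal weight and are active at the same time, with $\tau(J_1)<\tau(J_2)$. Then $\rho(J_2)<\rho(J_1)$ and $\sigma(J_2)\ge u(\tau(J_1),\tau(J_2))$.
\end{lem}

\begin{proof}
Job $J_2$ is processed while $J_1$ is pending. By Lemma \ref{lem:order} it does not dominate $J_1$, so $J_1$ dominates $J_2$. By the same lemma, $J_2$ was released after $\tau(J_1)$. Equal values of $\rho$ would thus make $J_2$ precede $J_1$, so $\rho(J_2)<\rho(J_1)$. In addition, \eqref{eq:floor} gives $a(J_2)\ge\sigma(J_1)$.

Let $u=u(\tau(J_1),\tau(J_2))$. At time $\tau(J_1)$ the top job is $J_1$, so $[\sigma(J_1),u)$ is occupied by $J_1$ and jobs that precede it. By Proposition \ref{prop:layout}(b) and (c), this is still true at time $\tau(J_2)$. Hence $J_2$ then occupies no point below $u$.
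\end{proof}

\section{The $O(\log M)$-Competitive Deterministic Algorithm}\label{sec:det}

We first describe a general procedure for rounding $\F$. Both of our algorithms are instances of it.

\begin{defn}
A \emph{cell} is an interval $[i\lambda,(i+1)\lambda)$, where $\lambda$ is a power of $2$ and $i\ge0$ is an integer. For a started job $J$, let $C(J)$ be the highest cell of length $w(J)/8$ inside $[0,\sigma(J))$.
\end{defn}

Any two cells are nested or disjoint. Since $\sigma(J)\ge w(J)/4$, we have
\begin{equation}\label{eq:cell}
C(J)\subseteq\bigl(\sigma(J)-\tfrac{w(J)}4,\ \sigma(J)\bigr)\qquad\text{and}\qquad\min C(J)\ge\tfrac{w(J)}8.
\end{equation}

The procedure has two inputs. The first is a rule that assigns each job to a \emph{group} when it is started. The second is a \emph{marker} $z_I\in I$ for each group and each cell $I$. We write $z(J)$ for the marker of $C(J)$ in the group of $J$.

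\begin{defn}
Let $G$ and $J$ be started jobs.
\begin{itemize}
\item $G$ \emph{covers} $J$ if they are in the same group, $\tau(J)\le\tau(G)$, $C(J)\subseteq C(G)$ and $z(J)\ge z(G)$.
\item $G$ \emph{ranks above} $J$ if $w(G)>w(J)$, or if $w(G)=w(J)$ and $\tau(G)>\tau(J)$.
\end{itemize}
\end{defn}

Covering is reflexive and transitive, and a job ranks above every other job that it covers.

The procedure divides the fluid volume $q_t(J)$ of each pending job into \emph{portions} of positive volume. Each portion has an \emph{owner}, which is the job that holds this volume in the real schedule.

\medskip
\begin{algorithm}[H]
\caption{Rounding the fluid schedule}\label{alg:round}
When a job $J$ is released, its volume forms one portion, owned by $J$.\\
While $\F$ processes a job $G$:\\
\Indp
Deduct the processed volume from some portion of $G$, and let $O$ be its owner.\\
\eIf{some job $J\ne G$ covered by $G$ has a portion whose owner $O'$ ranks below $G$}
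{process $O'$, and move volume at unit rate from that portion to a portion of $J$ owned by $O$.}
{process $O$.}
\Indm
\end{algorithm}
\medskip

The chosen portions are kept until one of them is exhausted or $\F$ switches jobs, so the number of preemptions is finite.

The \emph{deterministic algorithm} is Algorithm \ref{alg:round} with one group for each weight, and with every marker at the left endpoint of its cell.

\section{Analysis of the Deterministic Algorithm}

\begin{thm}\label{thm:det}
The algorithm of Section \ref{sec:det} is $O(\log M)$-competitive.
\end{thm}

Everything in this section, apart from the proof of the theorem itself, holds for arbitrary groups and markers. The first statement shows that Algorithm \ref{alg:round} defines a valid schedule.

\begin{prop}\label{prop:own}
The real remaining volume of a job equals the total volume of the portions that it owns. A job that is not yet started owns its whole volume. The owner of a portion of a started job $J$ covers $J$. Volume only ever moves to an owner of higher rank.
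\end{prop}

\begin{proof}
A release and the second branch of the algorithm clearly preserve these statements. In the first branch, $O$ gains as much as it loses, and $O'$ loses exactly the amount by which it is processed. Also, $O$ covers $G$ and $G$ covers $J$, so $O$ covers $J$. Finally, $O$ ranks at least as high as $G$, which ranks above $O'$.
\end{proof}

\begin{lem}\label{lem:small}
At time $\tau(G)$, the jobs other than $G$ that $G$ covers have total fluid volume at most $p(G)/2$.
\end{lem}

\begin{proof}
Let $t=\tau(G)$, and write $w,\rho,\sigma$ for the parameters of $G$. By \eqref{eq:cell}, every job $J$ covered by $G$ has $w(J)\le w$ and $\sigma(J)>\sigma-w/4$. We split the pending jobs $J\ne G$ covered by $G$ into two sets.

First consider those that $G$ precedes. Since $G$ is the top job, $[\sigma,H(t))$ is occupied by $G$ and jobs that precede it. So these jobs lie in $(\sigma-w/4,\sigma)$, and their volume is at most $\rho w/4$.

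The others belong to $\Dom_t(G)$. If there are any, let $J$ be one with the lowest base. Their volume is at most $Q_t(G,J)$. By Lemma \ref{lem:order},
\[
\sigma(J)+\min\bigl(w/4,\ Q_t(G,J)/\rho\bigr)\le a(G)\le\sigma<\sigma(J)+w/4,
\]
so $Q_t(G,J)<\rho w/4$. The total is at most $\rho w/2\le p(G)/2$.
\end{proof}

\begin{defn}
A job $G$ is \emph{mature} at time $t$ if $q_t(G)\le p(G)/2$. This includes the jobs that $\F$ has completed. If an active job $J$ is covered by some mature job, the highest-ranking such job is the \emph{leader of $J$}. A \emph{leader} is a job that is the leader of some active job.
\end{defn}

\begin{lem}\label{lem:leader}
At every time $t$, $W(t)$ is at most $2H(t)$ plus the total weight of the leaders.
\end{lem}

\begin{proof}
A released job $J$ that is not mature occupies length more than $w(J)/2$. Such jobs therefore weigh at most $2H(t)$ in total. We show that every mature job that is alive in the real schedule is a leader.

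For a started job $G$, consider the portions of the jobs $J\ne G$ covered by $G$. Let $R_G$ be the total volume of those whose owner ranks below $G$. At time $\tau(G)$ we have $R_G\le p(G)/2$, by Lemma \ref{lem:small}. From then on $R_G$ never increases, because the set of covered jobs is fixed and volume only moves up in rank. While $R_G>0$, it decreases at unit rate whenever $\F$ processes $G$. Hence $R_G=0$ once $G$ is mature. The owners of the portions of $G$ itself cover $G$, so they do not rank below $G$ either.

Now let $O$ be mature and alive in the real schedule. It owns a portion of an active job $J$, which it covers. By the previous paragraph, $O$ ranks at least as high as every mature job that covers $J$. So $O$ is the leader of $J$.
\end{proof}

\begin{prop}\label{prop:count}
At every time $t$:
\begin{enumerate}[label=(\alph*)]
\item A leader is the last-started mature job among those with its group and its cell.
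\item Every leader has weight less than $8H(t)$, and a group has at most $8H(t)/w$ leaders of weight $w$.
\item A group has no more leaders than active jobs.
\end{enumerate}
\end{prop}

\begin{proof}
For (a), a later job with the same group and cell has higher rank and covers everything that the earlier one covers. For (b), the cell of a leader of weight $w$ contains the cell of an active job, so it meets $[0,H(t))$. By \eqref{eq:cell}, its left endpoint is a positive multiple of $w/8$ below $H(t)$. By (a), the leaders of a group have distinct cells. Part (c) holds because each active job has at most one leader, which is in its own group.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:det}]
By Lemma \ref{lem:same}, at most $L$ jobs of each weight are active. By Proposition \ref{prop:count}, the leaders of weight $w$ thus weigh at most $\min(Lw,8H(t))$ in total, and there are none unless $w<8H(t)$. There are at most $K$ weights. Lemma \ref{lem:leader} and Observation \ref{obs:sum} give
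\[
W(t)\le\bigl(2+8\min(K,\log L+3)\bigr)H(t).
\]
The theorem follows from \eqref{eq:KL}, Theorem \ref{thm:height} and Observation \ref{obs:local}.
\end{proof}

\section{The $O(\log\log M)$-Competitive Randomized Algorithm}\label{sec:rand}

The randomized algorithm is Algorithm \ref{alg:round} with the following groups and markers.

\textbf{Groups.} When a job $J$ is started, compute $K$ and $L$ for the jobs released so far. Let $\kappa$ be the smallest number of the form $2^{2^j}$, with $j\ge0$ an integer, that is at least $\min(K,\log L)$. Assign $J$ to the group
\[
\bigl(\kappa,\ \lfloor(\log w(J))/\kappa\rfloor\bigr).
\]
We call $\kappa$ the \emph{width} of the group. A group of width $\kappa$ contains at most $\kappa$ different weights.

\textbf{Markers.} All markers are independent, and each is drawn when it is first needed. In a group of width $\kappa$, the marker of a cell $I$ has the distribution
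\begin{equation}\label{eq:marker}
\Pr\bigl[z_I\le\min I+\theta|I|\bigr]=\frac{(\kappa+1)^\theta-1}{\kappa},\qquad0\le\theta\le1.
\end{equation}

\section{Analysis of the Randomized Algorithm}

\begin{thm}\label{thm:rand}
The algorithm of Section \ref{sec:rand} is $O(\log\log M)$-competitive.
\end{thm}

The fluid schedule, the cells, the groups and the set of mature jobs do not depend on the markers. Fix a time $t$, and write $H=H(t)$. If $H=0$ then no job is alive, so assume $H>0$. Until the proof of the theorem, we also fix one group, of width $\kappa$, and consider only its jobs. We cut the axis into segments, bound the cells attached to them in Lemma \ref{lem:segments}, and charge the leaders to the segments in Lemma \ref{lem:charge}.

\begin{defn}
Let $\mathcal I$ be the set of cells of the jobs that are mature at time $t$.
\begin{itemize}
\item For $I\in\mathcal I$, let $G_I$ be the last-started mature job with cell $I$. Set $u_I=u(\tau(G_I),t)$ and
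\[
Y_I=\{y\in I:z_I\le y<u_I\}.
\]
\item The \emph{holder} of a point $y$ is the longest cell $I\in\mathcal I$ with $y\in Y_I$, if there is one.
\item A \emph{segment} is a maximal interval $Z$ of points that have the same holder. We denote this holder by $I(Z)$.
\end{itemize}
\end{defn}

The numbers $u_I$ are deterministic and at most $H$. The segments are disjoint half-open subintervals of $[0,H)$.

\begin{lem}\label{lem:segments}
$\E\bigl[\sum_Z|I(Z)|\bigr]\le4H\ln(\kappa+1)$, where the sum is over all segments.
\end{lem}

\begin{proof}
Call a cell \emph{primary} if it is the holder of its own marker. Suppose that a segment $Z$ does not begin at the marker of $I(Z)$. Then the points just below $Z$ also lie in $Y_{I(Z)}$, so they belong to a segment whose holder is strictly longer. The segments thus split into runs of adjacent segments. Each run begins at the marker of a primary cell, and along a run the length of the holder at least halves at each step. Consequently
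\begin{equation}\label{eq:runs}
\sum_Z|I(Z)|\le2\sum_{I\text{ primary}}|I|.
\end{equation}

Let $c=\ln(\kappa+1)$ and $\Phi_I(y)=\Pr[z_I\le y]$. By \eqref{eq:marker}, we have $|I|\,\Phi_I'(y)=c\,(\Phi_I(y)+1/\kappa)$ on $I$. Let $\pi_I(y)$ be the probability that $y$ lies in no set $Y_{I'}$ with $|I'|>|I|$. This event depends only on the markers of longer cells, which are independent of $z_I$. Integrating over $y\in I\cap[0,u_I)$, we get
\begin{align*}
|I|\cdot\Pr[I\text{ is primary}]
&=\int|I|\,\Phi_I'(y)\,\pi_I(y)\,dy\\
&\le c\int\Phi_I(y)\,\pi_I(y)\,dy+\frac c\kappa\,|I\cap[0,H)|.
\end{align*}
The last integral is the expected length of the set of points whose holder is $I$. These integrals sum to at most $H$ over all $I\in\mathcal I$. The cells in $\mathcal I$ have at most $\kappa$ different lengths, so the terms $|I\cap[0,H)|$ sum to at most $\kappa H$. The expected total length of the primary cells is therefore at most $2cH$, and \eqref{eq:runs} gives the lemma.
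\end{proof}

A job $G_I$ cannot cover jobs that were started after it, so a segment may contain markers of jobs with lighter leaders. Lemma \ref{lem:same} shows that there are few such markers.

\begin{lem}\label{lem:charge}
For every choice of the markers, the leaders of the group have total weight at most
\[
24\sum_Z|I(Z)|+24(\log\kappa+3)H.
\]
\end{lem}

\begin{proof}
By Proposition \ref{prop:count}(a), every leader is $G_I$ for some $I\in\mathcal I$, and its weight is $8|I|$. Choose an active job $J$ whose leader is $G_I$. Since $G_I$ covers $J$, the job $J$ has been active throughout $[\tau(G_I),t]$, and so $\sigma(J)\le u_I$. Hence $z_I\le z(J)<u_I$ and $z(J)\in I$, that is, $z(J)\in Y_I$. The point $z(J)$ therefore lies in a segment $Z$ with $I(Z)\supseteq I$. We charge the cell $I$ to $Z$.

Fix a segment $Z$, and let $I'=I(Z)$. Call a point \emph{late} if it is less than $u_{I'}$ and equals $z(J)$ for an active job $J$ started after $G_{I'}$.

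\textbf{Claim 1:} Every cell $I\ne I'$ charged to $Z$ contains a late point of $Z$.

Let $J$ be the job chosen for $I$. The mature job $G_{I'}$ is heavier than the leader $G_I$ of $J$, so it does not cover $J$. But $C(J)\subseteq I'$ and $z(J)\in Y_{I'}$. The only condition for covering that can fail is $\tau(J)\le\tau(G_{I'})$, so $z(J)$ is late.

\textbf{Claim 2:} There are at most $3\kappa$ late points.

Consider the active jobs $J$ of one weight $w$ that were started after $G_{I'}$ and have $z(J)<u_{I'}$. The height has been at least $u_{I'}$ since $\tau(G_{I'})$. By Lemma \ref{lem:same}, all of these jobs except the first to start have $\sigma(J)\ge u_{I'}$. For each of those, \eqref{eq:cell} puts the left endpoint of $C(J)$ in the open interval $(u_{I'}-w/4,\,u_{I'})$. This interval contains at most two multiples of $w/8$. So each weight contributes at most three markers, which proves the claim.

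We now add up the lengths of the cells charged to $Z$. The cell $I'$ contributes at most $|I'|$. Consider a length $\lambda<|I'|$. If $\lambda>|Z|$, at most two cells of length $\lambda$ meet $Z$, and all such lengths together contribute at most $2|I'|$. If $\lambda\le|Z|$, at most $|Z|/\lambda+2\le3|Z|/\lambda$ cells of length $\lambda$ meet $Z$, and by the two claims at most $3\kappa$ are charged. They contribute at most $3\min(\kappa\lambda,|Z|)$. By Observation \ref{obs:sum}, the total length charged to $Z$ is at most
\[
3|I(Z)|+3(\log\kappa+3)|Z|.
\]
Summing over $Z$ and multiplying by $8$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rand}]
By Lemmas \ref{lem:segments} and \ref{lem:charge}, the leaders of one group of width $\kappa$ have expected weight $O(H\log\kappa)$. We show that the same bound holds for all groups of width $\kappa$ together. Consider the last time up to $t$ at which a job joined such a group. The jobs released by then satisfy $K\le\kappa$ or $L\le2^\kappa$.

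\textbf{Case 1: $K\le\kappa$.} At most two groups of width $\kappa$ are nonempty, and we are done.

\textbf{Case 2: $L\le2^\kappa$.} By Lemma \ref{lem:same} and Proposition \ref{prop:count}(c), each group of width $\kappa$ has at most $\kappa2^\kappa\le4^\kappa$ leaders. Let $b=\lfloor\log(8H)/\kappa\rfloor$. By Proposition \ref{prop:count}(b), only the groups $(\kappa,b-i)$ with $i\ge0$ can have leaders. The three groups with $i\le2$ contribute $O(H\log\kappa)$ in expectation. For $i\ge3$, every weight in the group is less than $8H\cdot2^{-(i-1)\kappa}$, so its leaders weigh at most $8H\cdot2^{-(i-3)\kappa}$. These bounds sum to at most $16H$.

The value $\log\kappa$ doubles from one width to the next, and by \eqref{eq:KL} no width used exceeds $(\log M+2)^2$. So all leaders together have expected weight $O(H\log\log M)$. Lemma \ref{lem:leader} and Theorem \ref{thm:height} give $\E[W(t)]=O(\log\log M)\cdot W^*(t)$, and Observation \ref{obs:local} completes the proof.
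\end{proof}

\section{The $\Omega(\log M)$ Lower Bound for Deterministic Algorithms}

\begin{thm}\label{thm:lower}
For every deterministic online algorithm and every integer $k\ge4$, there is an instance with $W\le2^k$ and $\log P,\log D=O(k2^k)$ on which the algorithm pays at least $k/48$ times the optimum. Consequently, every deterministic algorithm has ratio $\Omega(\log M)$ on instances whose three ratios are at most $P,D,W$.
\end{thm}

We may assume that the algorithm is non-idling, since idle time can be filled without delaying any job. Let $\beta=2\cdot3^k$ and $v_i=1-\beta^{-i}$. The adversary makes a sequence of moves. Between moves, the total remaining volume is $v_n$ for an integer $n$ called the \emph{position}. The adversary also keeps counters $m_1,\dots,m_k$. Initially $n$ and all counters are $0$.

\medskip
\begin{itemize}
\item \textbf{Light move.} If $n<m_j+2^{j+1}$ for all $j$, release a job of weight $1$ and volume $v_{n+1}-v_n$, and increase $n$ by $1$. No time passes.
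\item \textbf{Heavy move.} Otherwise, let $j$ be the largest index with $n\ge m_j+2^{j+1}$. We call this a $j$-move. Release a job of weight $2^j$ and volume $\beta^{-(n-2^j)}$, which raises the total volume to at least $1$. Then wait while the total volume falls through $v_{n+1},v_n,v_{n-1},\dots$. Stop at the first of these values $v_m$ at which the new job has remaining volume at most $2\beta^{1-m}$ in the algorithm. We call $m$ the \emph{level} of the move and of its job. Set $n$ and $m_1,\dots,m_j$ to $m$.
\end{itemize}
\medskip
The sequence ends after the first $k$-move.

\begin{prop}\label{prop:move}
A $j$-move from position $n$ stops at a level $m$ with $n-2^j<m\le n+1$. At that time its job has remaining volume at least $\beta^{-m}$. During the move, the algorithm spends at most $3\beta^{1-m}$ time on older jobs.
\end{prop}

\begin{proof}
For $m=n-2^j+1$, even the initial volume of the job meets the stopping condition. This gives the range of $m$. Let $q$ be the remaining volume of the job when the move stops. If $m=n+1$, then $q\ge v_{n+1}-v_n\ge\beta^{-m}$. Otherwise the move did not stop at $v_{m+1}$, so $q>2\beta^{-m}-(v_{m+1}-v_m)\ge\beta^{-m}$. The volume of the older jobs fell from $v_n$ to $v_m-q$, a drop of at most $\beta^{-m}+2\beta^{1-m}\le3\beta^{1-m}$.
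\end{proof}

Every move thus raises the position by at most $1$, and a $j$-move raises $m_j$ by more than $2^j$. It follows by induction that between moves
\begin{equation}\label{eq:counters}
m_k\le\dots\le m_1\le n\qquad\text{and}\qquad n\le m_j+2^{j+1}\ \text{ for all }j.
\end{equation}

\begin{prop}\label{prop:moves}
The sequence ends after at most $3^{k-1}$ heavy moves, with at most $4$ light moves before each. The final position satisfies $2^k<n\le2^{k+1}+1$.
\end{prop}

\begin{proof}
Let $j<k$, and consider a maximal stretch of moves that has no heavy move of index above $j$. At its beginning $m_j=m_{j+1}$. After two $j$-moves we have $m_j>m_{j+1}+2^{j+1}$, so a third would need $n>m_{j+1}+2^{j+2}$, contrary to \eqref{eq:counters}. By induction on $j$, the stretch contains at most $2+3(3^{j-1}-1)=3^j-1$ heavy moves. The bound on light moves follows from $m_1\le n\le m_1+4$. So the $k$-move is reached after at most $3^{k-1}-1$ other heavy moves. It is made from position $2^{k+1}$, and Proposition \ref{prop:move} gives the final position.
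\end{proof}

\begin{lem}\label{lem:opt}
Between moves, some offline schedule has living weight at most $n$.
\end{lem}

\begin{proof}
For every $0\le i\le n$, we maintain a non-idling schedule and a set $S_i$ of weight at most $i$ whose remaining volume in that schedule is at least $v_i$. The set $S_n$ then contains every job alive in its schedule, which proves the lemma. We begin with $S_0=\emptyset$.

In a light move, form $S_{n+1}$ by adding the new job to $S_n$, with the schedule of $S_n$. In a $j$-move, form $S_{n+1}$ in the same way from $S_{n-2^j}$. It has weight at most $n$ and volume at least $1$. While the adversary waits, each schedule processes jobs outside its set whenever it can. The total volume stays at least $v_m$, where $m$ is the level of the move. So $S_i$ keeps volume at least $v_i$ for every $i\le m$.
\end{proof}

Call the job of a heavy move \emph{safe} as long as every later heavy move has a level at least $2$ above its own.

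\begin{lem}\label{lem:safe}
Let $n$ be the final position. At the end of the sequence, the safe jobs have total weight at least $kn/12$. Each of them has remaining volume at least $\beta^{-n}/2$ in the algorithm.
\end{lem}

\begin{proof}
A safe job has a level $m\le n$. By Propositions \ref{prop:move} and \ref{prop:moves}, it had volume at least $\beta^{-m}$ after its own move, and it has since lost at most $3^{k-1}\cdot3\beta^{-m-1}=\beta^{-m}/2$.

For each $j$, list the currently safe jobs of weight at least $2^j$ in order of release, after a dummy entry of level $0$. The levels increase along the list. We prove two statements by induction over the moves, for all $j$ at once:
\begin{itemize}
\item The last entry has level $m_j$.
\item The level of an entry of weight $2^i$ exceeds that of the previous entry by at most $2^{j+1}+i$.
\end{itemize}
Consider an $i$-move of level $m$, and recall that $m\ge m_i+2$. If $i<j$, then $m\ge m_j+2$, so the list does not change. If $i\ge j$, the move deletes the entries of level at least $m-1$, appends its own job, and sets $m_j=m$. If nothing is deleted, \eqref{eq:counters} shows that the new gap is at most $2^{j+1}+1$. Otherwise, the first deleted job has level at least $m-1$, which exceeds the old value of $m_i$. So that job is not on the list for $i$, and its weight is $2^{i'}$ with $i'<i$. The new gap is then at most $(2^{j+1}+i')+1\le2^{j+1}+i$. This completes the induction.

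At the end, $m_j=n$ for all $j$. So the number $N_j$ of safe jobs of weight at least $2^j$ satisfies $N_j\ge n/(2^{j+1}+k)$. For $j\ge k/2$ we have $2^j\ge k$, and hence $N_j\ge n/(3\cdot2^j)$. The total weight of the safe jobs is at least
\[
\sum_{j=1}^k2^{j-1}N_j\ge\frac k2\cdot\frac n6.\qedhere
\]
\end{proof}

It remains to make this gap last, which we do with the usual stream of short jobs \cite{BLMP,BC}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Let $n$ be the final position, and set $\varepsilon=\beta^{-n}/2$ and $\eta=\varepsilon/(kn)$. For one time unit from the end of the last move, release a job of weight $1$ and volume $\eta$ every $\eta$ time units.

Consider any moment of this stream. If the algorithm has spent less than $\varepsilon$ time on older jobs since the stream began, all safe jobs are still alive. Otherwise the stream jobs have remaining volume at least $\varepsilon$, so at least $kn$ of them are alive. By Lemma \ref{lem:safe}, the algorithm pays at least $kn/12$.

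Offline, follow the schedule of Lemma \ref{lem:opt}, process each stream job on arrival, and then finish the rest. The job of a heavy move has volume at most $\beta^{-2}$, and the move lasts at most twice that long. By Proposition \ref{prop:moves}, the moves take total time at most $2\cdot3^{k-1}\beta^{-2}$ and release total weight at most $3^{k-1}(2^k+4)$. The cost before the stream is thus at most $(2^k+4)/18\le n$. The cost during the stream is at most $n+1$. The cost after it is at most $n$, since less than one unit of volume remains. So the optimum is at most $4n$, and the ratio is at least $k/48$.

All weights lie in $[1,2^k]$. All volumes lie between $\beta^{-2^{k+1}-1}/(2kn)$ and $1$. Hence $\log P$ and $\log D$ are $O(k2^k)$. For given bounds $P,D,W$ with $M$ sufficiently large, the choice $k=\lfloor\frac12\log M\rfloor$ respects all three. For bounded $M$, the bound $\Omega(\log M)$ is trivial.
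\end{proof}

\end{document}
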